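\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dgh}{d_{\mathrm{GH}}}
\newcommand{\dst}{d^{G}_{\mathrm{st}}}
\newcommand{\dis}{\mathrm{dis}}
\newcommand{\vrm}{\mathrm{VR}^{\mathrm{m}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

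\title{Linear Models for $G$-Metric Spaces\\ and\\ an Equivariant Sphere Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let a compact group $G$ act by isometries on a compact metric space whose ordinary Gromov--Hausdorff distance to the round $n$-sphere is less than an absolute constant. We show that the action has a unique linear model $G\to\mathrm{O}(n+1)$. The model describes the equivariant homotopy type of the space at a coarse scale and, after a join with a representation sphere, its equivariant geometry up to an error of optimal order. No constant depends on $n$ or on $G$. We deduce that finite groups of almost isometries of $\Sp^n$ embed in $\mathrm{O}(n+1)$, and we obtain a space form theorem in positive curvature.
\end{abstract}

\tableofcontents

\section{Introduction.}

This paper concerns metric spaces that have symmetries and are close to a round sphere. No action on the sphere is given, and no curvature or regularity condition is imposed on the space. Our main result produces the missing action.

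\begin{maintheorem}[Linear models]
There are absolute constants $\eps_0>0$ and $C\geq1$, with $C\eps_0\le\frac18$, for which the following holds. Let $G$ be a compact group, let $n\geq 1$, and let $X$ be a compact $G$-metric space with
$$\dgh(X,\Sp^n)<\eps\leq\eps_0.$$
Then there is an orthogonal representation $V$ of $G$, of dimension $n+1$, such that:
\begin{enumerate}
\item $\dst(X,\Sp(V))\leq C\eps$, whereas $\dst(X,\Sp(W))\geq\frac12-C\eps$ for every nonzero representation $W\not\cong V$.
\item An element of $G$ that acts trivially on $V$ moves each point of $X$ by at most $C\eps$.
\item If $G$ is finite and $C\eps\leq r\leq\frac\pi3$, there are $G$-maps
$$\Phi:\vrm(X;r)\longrightarrow\Sp(V)\quad\text{and}\quad\Psi:\Sp(V)\longrightarrow\vrm(X;r)$$
such that $\Phi\circ\Psi$ is $G$-homotopic to the identity, and $\Psi\circ\Phi$ is $G$-homotopic inside $\vrm(X;r+C\eps)$ to the inclusion.
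\end{enumerate}
\end{maintheorem}

The statement uses the following notation.
\begin{itemize}
\item $\Sp(V)$ is the unit sphere of $V$ with its geodesic metric, and $\Sp^n=\Sp(\R^{n+1})$.
\item $\dgh$ is the usual Gromov--Hausdorff distance, which ignores the action.
\item $\dst(X,Y):=\inf_U\dgh^G\big(X*\Sp(U),Y*\Sp(U)\big)$. Here $\dgh^G$ is the $G$-Gromov--Hausdorff distance of Lim and M\'emoli \cite{LM}, $*$ is the spherical join, and $U$ ranges over the finite-dimensional representations of $G$; see Section~\ref{sec:joins}.
\item $\vrm(X;r)$ is the Vietoris--Rips metric thickening. It consists of the probability measures on $X$ with finite support of diameter less than $r$, and carries the weak topology.
\end{itemize}
We call $V$ the \emph{linear model} of $X$. By item 1 it is unique up to isomorphism. The three items are proved in Propositions~\ref{prop:stable}, \ref{prop:kernel} and~\ref{prop:vr}.

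\medskip
The rigidity theorems of \cite{LM}, and the equivariant Latschev theorem of Halder, Sau and Sen \cite{HSS}, begin with two actions that are close for $\dgh^G$ and compare their $G$-homotopy types. The Main Theorem begins with one action and with the weaker distance $\dgh$. It ends with a representation, which is a finer invariant than a $G$-homotopy type.

The difficulty lies in the independence of $n$. In high dimensions an almost isometry of $\Sp^n$ can be far from every isometry, so the action cannot be linearized one group element at a time; see Remark~\ref{rem:history}. We encode $X$ instead by a nonlinear \emph{approximate projection} on a large representation. The central step, Theorem~\ref{thm:chain}, deforms any such map to a linear projection while keeping its defect within an absolute constant factor. The deformation comes from averaging over a random perturbation, whose law is found by a fixed point argument.

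Here are three consequences, each valid below an absolute threshold.
\begin{itemize}
\item A finite or compact Lie group of homeomorphisms of $\Sp^n$ of small distortion is isomorphic to a subgroup of $\mathrm{O}(n+1)$ (Theorem~\ref{thm:homeo}). This is false without the distortion bound.
\item A closed manifold with $\sec\geq1$ whose universal cover has radius close to $\pi$ is homotopy equivalent to a spherical space form (Theorem~\ref{thm:radius}).
\item If a closed manifold is close to $\Sp^n$, relative to its convexity radius and an upper curvature bound, then every finite isometric action on it is equivariantly homotopy equivalent to a linear one (Corollary~\ref{cor:HG}).
\end{itemize}
Uniqueness of the model rests on an explicit estimate: the spheres of two inequivalent representations are at $\dgh^G$-distance greater than $\frac12$ (Theorem~\ref{thm:gap}). A related argument shows that $\dgh^G$ detects stable equivariant tangent bundles of manifolds of bounded geometry (Theorem~\ref{thm:tangent}). We do not know whether the joins in item 1 can be dropped; see Question~\ref{q:unstable}. Items 2 and 3, and all the applications, involve no joins.

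\section{Preliminaries.}

We use the following conventions throughout.
\begin{itemize}
\item Maps are continuous; functions need not be. The symbol $\simeq_G$ denotes $G$-homotopy.
\item $G$ is a compact Hausdorff group with Haar probability measure $dg$. A \emph{$G$-metric space} is a metric space with a continuous action of $G$ by isometries. A \emph{representation} is real, orthogonal, continuous and finite-dimensional.
\item $O(a)$ denotes a number or a vector whose norm is at most an \emph{absolute} constant times $a$. The parameters $\eps,\delta,\eta$ are positive and smaller than a suitable absolute constant.
\item For $R\subseteq X\times Y$, $\dis(R)$ is the supremum of $|d(x,x')-d(y,y')|$ over $(x,y),(x',y')\in R$. The distortion of a function is that of its graph. An \emph{$\eps$-isometry} is a function with distortion at most $\eps$ and $\eps$-dense image.
\item Following \cite{LM}, $\dgh^G(X,Y)$ is half the infimum of $\dis(R)$ over the $G$-invariant $R\subseteq X\times Y$ that project onto both factors. Such an $R$ is a \emph{$G$-correspondence}.
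\end{itemize}

One construction will be used several times. Let $N$ be a finite set, $Z$ a metric space, and $w:N\to Z$ a function with $\rho$-dense image. For $z\in Z$, let $\sigma(z)$ be the probability measure on $N$ proportional to
\begin{equation}\label{eq:weights}
\sum_{i\in N}\max\{0,\,2\rho-d(z,w(i))\}\,\delta_i .
\end{equation}
Then $\sigma$ is continuous, and $\sigma(z)$ charges only those $i$ with $d(z,w(i))<2\rho$. If $w$ is equivariant, so is $\sigma$.

For instance, let $X$ be compact and let $f:X\to\Sp^n$ be a function of distortion at most $\eps$. Take for $N$ an $\eps$-net of $X$. Normalizing $\int f\,d\sigma(x)$ gives a \emph{map} $X\to\Sp^n$ within $O(\eps)$ of $f$.

\subsection{Joins and the stable distance.}\label{sec:joins}

For points of a metric space put $c(x,x'):=\cos\min\{d(x,x'),\pi\}$.

\begin{definition}[{Spherical join \cite[Section I.5]{BH}}]
Let $U$ be a representation. The points of $X*\Sp(U)$ are the pairs $(sx,u)$ with $x\in X$, $s\geq0$, $u\in U$ and $s^2+|u|^2=1$, where $x$ is forgotten when $s=0$. The metric takes values in $[0,\pi]$ and is given by
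$$\cos d\big((sx,u),(s'x',u')\big)=ss'\,c(x,x')+\ip{u}{u'}.$$
The group acts diagonally.
\end{definition}

Thus $\Sp(V)*\Sp(U)=\Sp(V\oplus U)$ and $(X*\Sp(U))*\Sp(U')=X*\Sp(U\oplus U')$. For correspondences between spheres, the next lemma is a case of the join theorem of Kim, Lim and M\'emoli \cite{KLM}.

\begin{lemma}\label{lem:join}
For $R\subseteq X\times Y$, the relation formed by the pairs $\big((sx,u),(sy,u)\big)$ with $(x,y)\in R$ has distortion at most $\dis(R)$. Hence $\dgh^G(X*\Sp(U),Y*\Sp(U))\leq\dgh^G(X,Y)$.
\end{lemma}
\begin{proof}
The numbers $a=ss'$ and $b=\ip{u}{u'}$ satisfy $a\ge0$ and $a+|b|\leq1$. So $(a\cos\theta+b)^2+a^2\sin^2\theta\leq1$, which says that $\theta\mapsto\arccos(a\cos\theta+b)$ is $1$-Lipschitz on $[0,\pi]$.
\end{proof}

By adding the stabilizing representations, one sees from the lemma that $\dst$ satisfies the triangle inequality.

\subsection{Charts.}

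Errors in inner products usually lead to errors of square root order in distances. Density of the image prevents this loss.

\begin{definition}[Chart]
An \emph{$\eta$-chart} of a metric space $Y$ is a function $\phi:Y\to\Sp(E)$, where $E$ is a Euclidean space, that has $\eta$-dense image and satisfies $|\ip{\phi y}{\phi y'}-c(y,y')|\leq\eta$ for all $y,y'$.
\end{definition}

\begin{lemma}\label{lem:chart}
If $\phi$ is an $\eta$-chart, then for all finite families $y_i\in Y$ and $a_i\in\R$,
\begin{equation}\label{eq:norm}
\Big|\sum_i a_i\,\phi y_i\Big|=\sup_{y\in Y}\Big|\sum_i a_i\,c(y_i,y)\Big|+O(\eta)\sum_i|a_i|.
\end{equation}
If $\phi$ and $\phi'$ are two functions into unit spheres that satisfy \eqref{eq:norm}, then $d(\phi y,\phi y')=d(\phi' y,\phi' y')+O(\eta)$ for all $y,y'$.
\end{lemma}
\begin{proof}
By density, $|v|=\sup_y|\ip{v}{\phi y}|+O(\eta)|v|$ for every $v\in E$. This gives \eqref{eq:norm}. For the second assertion, \eqref{eq:norm} shows that $|\phi y\pm\phi y'|=|\phi'y\pm\phi'y'|+O(\eta)$. Two unit vectors $v,v'$ at angle $\theta$ satisfy $(|v+v'|,|v-v'|)=2(\cos\frac\theta2,\sin\frac\theta2)$, and $\theta$ is a Lipschitz function of this pair.
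\end{proof}

\section{A gap between representation spheres.}

\begin{theorem}\label{thm:gap}
If $V$ and $W$ are nonzero, non-isomorphic representations of a compact group $G$, then
$$\dgh^G(\Sp(V),\Sp(W))\geq\tfrac12\arctan\tfrac\pi2>\tfrac12.$$
\end{theorem}

Since $V\oplus U\cong W\oplus U$ implies $V\cong W$, the same bound holds for $\dst$.

\begin{example}
Let a generator of $\Z_p$ act on $\Sp^3\subset\C^2$ with eigenvalues $e^{2\pi i/p}$ and $e^{2\pi iq/p}$, where $q$ is prime to $p$. Lim and M\'emoli \cite{LM} show that two such actions are at distance at least $\frac{\pi}{8p}$ if their lens spaces are not homotopy equivalent. Theorem~\ref{thm:gap} gives the bound $\frac12$ for every $p$, as soon as $q_1\not\equiv\pm q_2$ modulo $p$.
\end{example}

\begin{remark}
\begin{enumerate}
\item No constant larger than $\frac\pi4$ is possible, because $\dgh(\Sp^n,\Sp^{n+1})\to\frac\pi4$ by \cite{KLM}.
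\item De Rham \cite{dR} proved that smoothly conjugate rotations of a sphere are linearly conjugate. Topological conjugacy is not enough, by Cappell and Shaneson \cite{CS}. So Theorem~\ref{thm:gap} separates some actions that have the same $G$-homeomorphism type.
\end{enumerate}
\end{remark}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:gap}}]
Suppose that $R$ is a $G$-correspondence with $\dis(R)<D<\arctan\frac\pi2$. Since $d(x,-x')=\pi-d(x,x')$, we may replace $R$ by $R\cup(-R)$ without changing its distortion. This is a form of the helmet trick of \cite{LMS}.

Fix $g\in G$ and let $A:=\overline{\langle g\rangle}\times\{\pm1\}$. This compact abelian group preserves $R$. For a character $\chi$ of $A$, let $V_\chi$ and $W_\chi$ be the real isotypic components belonging to $\{\chi,\bar\chi\}$. We claim that $\dim V_\chi=\dim W_\chi$ for all $\chi$. The claim implies that each $g$ has the same trace on $V$ and on $W$, so that $V\cong W$.

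Assume, say, that $\dim V_\chi>\dim W_\chi$. Put $\eta:=\frac12(D-\dis(R))$ and
$$Y_x:=\{y:(x',y)\in R\text{ for some }x'\text{ with }d(x,x')<\eta\}.$$
Construction \eqref{eq:weights}, applied to a finite subset of $R$, gives a map $f:\Sp(V)\to W$ with $f(x)\in\operatorname{conv}Y_x$. As $Y_{-x}=-Y_x$, we may replace $f$ by its odd part. By the Borsuk--Ulam theorem there is $x\in\Sp(V_\chi)$ for which $w:=f(x)$ is orthogonal to $W_\chi$. The projection onto $W_\chi$ is a positive multiple of $\int_A\operatorname{Re}\chi(a)\,a\,da$. Writing $\chi(a)=e^{i\theta}$ with $|\theta|\leq\pi$, we get
\begin{equation}\label{eq:zero}
\int_A\cos\theta\,\ip{aw}{w}\,da=0.
\end{equation}

We have $d(ax,x)=|\theta|$, so $d(ay,y')$ is within $D$ of $|\theta|$ for all $y,y'\in Y_x$. Hence $\ip{aw}{w}\geq\cos(|\theta|+D)$ when $|\theta|\leq\frac\pi2$, and $\ip{aw}{w}\leq\cos(|\theta|-D)$ when $|\theta|\geq\frac\pi2$. In both cases
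$$2\cos\theta\,\ip{aw}{w}\geq(1+\cos2\theta)\cos D-|\sin2\theta|\sin D .$$
The mean of $\cos2\theta=\operatorname{Re}\chi^2$ is $0$ or $1$. The character $\chi^4$ is uniformly distributed on the circle or on the $l$-th roots of unity for some $l$. So the mean of $|\sin2\theta|=\frac12|\chi^4-1|$ is $\frac2\pi$ or $\frac1l\cot\frac\pi{2l}\leq\frac2\pi$. Now \eqref{eq:zero} gives $0\geq\cos D-\frac2\pi\sin D$, contrary to the choice of $D$.
\end{proof}

\section{Approximate projections.}

\begin{definition}[$\delta$-projection]
Let $H$ be a representation. Let $P:H\to H$ be a $G$-map with $P(tx)=tP(x)$ for $t\geq0$, and put $Q:=\mathrm{id}-P$. We call $P$ a \emph{$\delta$-projection} if
$$|\ip{Px}{Qy}|\leq\delta\,|x|\,|y|\quad\text{for all }x,y\in H.$$
We write $\|P-P'\|:=\sup_{|x|=1}|Px-P'x|$.
\end{definition}

Linearity is not assumed. If $P$ is a $\delta$-projection, then so is $Q$.

\begin{lemma}\label{lem:basic}
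A $\delta$-projection with $\delta\leq1$ satisfies:
\begin{enumerate}
\item[(a)] $|Px|\leq2|x|$;
\item[(b)] $|\ip{Px}{y}-\ip{x}{Py}|\leq2\delta|x||y|$;
\item[(c)] $\big|P(\sum a_ix_i)-\sum a_iPx_i\big|\leq4\delta\sum|a_i||x_i|$ for every finite real linear combination;
\item[(d)] $|QPx|\leq5\delta|x|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Expanding $|Px+Qx|^2$ gives (a). The difference in (b) equals $\ip{Px}{Qy}-\ip{Qx}{Py}$. For (c), pair with a unit vector $y$ and use (b) to move every $P$ onto $y$. Finally, (a) and (b) for $Q$ give $|\ip{QPx}{y}|\leq|\ip{Px}{Qy}|+4\delta|x||y|$, which proves (d).
\end{proof}

Item (c) says that $P$ is quasi-linear in the sense of Kalton and Peck \cite{KP}. In high dimensions such maps need not be close to linear ones. Nevertheless, they can be joined to linear ones.

\begin{theorem}\label{thm:chain}
There are absolute constants $\delta_0>0$ and $K$ such that, for every $\delta$-projection $P$ on $H$ with $\delta\leq\delta_0$, there is a finite sequence of $K\delta$-projections
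$$P=P_0,\ P_1,\ \dots,\ P_m\qquad(m\geq1)$$
with $\|P_j-P_{j-1}\|\leq K\delta$, where $P_m$ is the orthogonal projection onto a subrepresentation of $H$.
\end{theorem}

\begin{remark}
The length $m$ is not bounded by an absolute constant, and no later estimate depends on it. To find the sequence, we smooth $P$ by adding noise to its argument and then zoom in at the origin. Smoothing may spoil the defining inequality at some scales and in some directions. We show that this does not happen, on average, at the scales and in the directions from which the noise is built. A fixed point argument then gives a noise that is built from its own worst cases.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:chain}.}

We need two published results.

\medskip\noindent
\textbf{The Fock space isometry} \cite[Theorem 1.1]{LP}. Let $\Pi$ be a Poisson process with finite intensity measure $\lambda$. For a functional $F=F(\Pi)$ put
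$$D_\tau F:=F(\Pi+\delta_\tau)-F(\Pi),\qquad T_kF(\tau_1,\dots,\tau_k):=\E\,D_{\tau_1}\cdots D_{\tau_k}F,\qquad T_0F:=\E F.$$
If $F$ and $F'$ are square integrable, then
\begin{equation}\label{eq:fock}
\E\ip{F}{F'}=\sum_{k\geq0}\frac1{k!}\ip{T_kF}{T_kF'}_{L^2(\lambda^k)}.
\end{equation}
We apply this to $H$-valued functionals, one coordinate at a time.

\medskip\noindent
\textbf{Ky Fan's inequality} \cite{Fan}. Let $\mathcal K$ be a nonempty compact convex subset of a Hausdorff topological vector space. Let $\Theta:\mathcal K\times\mathcal K\to\R$ be continuous in the first variable and affine in the second. Then some $\nu\in\mathcal K$ satisfies $\sup_\mu\Theta(\nu,\mu)\leq\sup_\mu\Theta(\mu,\mu)$.

\paragraph{Smoothing.}
Let $\Gamma$ be a centered Gaussian vector in $H$ whose covariance is a multiple of the identity, with $\E|\Gamma|^2=1$. For a centered random vector $Y$, independent of $\Gamma$ and with $\E|Y|^2\leq2$, put
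$$p_Y(x):=\E\big[P(Y+\Gamma+x)-P(Y+\Gamma)\big].$$
The same formula with $Q$ in place of $P$ gives $q_Y(x)=x-p_Y(x)$. By Lemma~\ref{lem:basic}(c),
\begin{equation}\label{eq:top}
|p_Y(x)-Px|\leq12\delta\quad\text{for }|x|=1.
\end{equation}
Differentiating the Gaussian density and using Lemma~\ref{lem:basic}(a), we see that $p_Y$ is smooth. Moreover, its first two derivatives are bounded on the unit ball in terms of $\dim H$ alone. Since $p_Y(0)=0$, we can fix $t_0\in(0,1)$, \emph{independent of $Y$}, such that
\begin{equation}\label{eq:bottom}
\big|t_0^{-1}p_Y(t_0x)-dp_Y(0)x\big|\leq\delta\quad\text{for }|x|=1.
\end{equation}

\paragraph{The noise.}
Let $\mathcal T:=[t_0,1]\times\Sp(H)\times\Sp(H)$, with $G$ acting on the last two factors. For $\tau=(t,x,y)$ put $a(\tau):=tx$ and $b(\tau):=ty$. Given a probability measure $\nu$ on $\mathcal T$, let $\Pi$ be a Poisson process with intensity $\lambda:=t^{-2}\nu$. For a Borel set $S\subseteq\mathcal T$ put
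$$A_S:=\int_S a\,d(\Pi-\lambda),\qquad B_S:=\int_S b\,d(\Pi-\lambda).$$
These vectors are centered, and $\E|A_S|^2=\E|B_S|^2=\nu(S)\leq1$. Let $Y_\nu$ be the sum of \emph{independent} copies of $A_{\mathcal T}$ and $B_{\mathcal T}$. Write $p_\nu$ and $q_\nu$ for the smoothings defined by $Y_\nu$, and put
$$\Delta_\nu(t,x,y):=t^{-2}\ip{p_\nu(tx)}{q_\nu(ty)}.$$

\begin{lemma}\label{lem:average}
For every probability measure $\nu$ on $\mathcal T$ we have $\int|\Delta_\nu|\,d\nu=O(\delta)$.
\end{lemma}
\begin{proof}
It suffices to show that $\int_S\Delta_\nu\,d\nu=O(\delta)$ for every Borel set $S$, since we may take for $S$ the set $\{\Delta_\nu>0\}$ and its complement. Put $F:=P(A_S)$ and $F':=Q(B_S)$, both computed from the same process $\Pi$. Their $L^2$-norms are at most $2$.

\smallskip\noindent
\textbf{Step 1.} $\sum_{k\neq1}\frac1{k!}\|T_kF\|^2=O(\delta^2)$, and likewise for $F'$.

For a unit vector $y$, Lemma~\ref{lem:basic}(b) gives $\ip{\E F}{y}=\E\ip{A_S}{Py}+O(\delta)=O(\delta)$. This handles $k=0$. Next, give each point of $\Pi$ one of two colors, independently and with equal probabilities. The result is a Poisson process on $\mathcal T\times\{1,2\}$. We have $A_S=A^1+A^2$, where $A^i$ is the centered sum over the points of color $i$. By Lemma~\ref{lem:basic}(c), the functional
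$$F_0:=P(A_S)-P(A^1)-P(A^2)$$
satisfies $\E|F_0|^2=O(\delta^2)$. A $k$-fold difference that involves both colors annihilates $P(A^1)$ and $P(A^2)$. So $T_kF_0=T_kF$ at all such $k$-tuples. For $k\geq2$, the proportion of colorings that involve both colors is $1-2^{1-k}\geq\frac12$. Formula \eqref{eq:fock} for the colored process now gives $\sum_{k\geq2}\frac1{k!}\|T_kF\|^2\leq2\,\E|F_0|^2$.

\smallskip\noindent
\textbf{Step 2.} In $L^2(\lambda)$ we have $T_1F=\mathbf 1_S\cdot(p_\nu\circ a)+O(\delta)$ and $T_1F'=\mathbf 1_S\cdot(q_\nu\circ b)+O(\delta)$.

The restrictions of $\Pi$ to $S$ and to its complement are independent. So $Y_\nu+\Gamma$ has the law of $A_S+Z$, where $Z$ is independent of $A_S$ and $\E|Z|^2\leq3$. Put $\psi(w):=\E[P(w+Z)-P(Z)]$ and $\widetilde F:=\psi(A_S)$. Adding a point $\tau$ to $\Pi$ changes $A_S$ by $\mathbf 1_S(\tau)a(\tau)$. Hence $T_1\widetilde F=\mathbf 1_S\cdot(p_\nu\circ a)$ exactly. By Lemma~\ref{lem:basic}(c), $|\widetilde F-F|\leq4\delta(|A_S|+2)$. So \eqref{eq:fock} gives $\|T_1\widetilde F-T_1F\|=O(\delta)$. The argument for $F'$ is the same, with $Q$ and $B_S$ in place of $P$ and $A_S$.

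\smallskip\noindent
\textbf{Step 3.} By Step 2, and then by \eqref{eq:fock} and Step 1,
\begin{align*}
\int_S\Delta_\nu\,d\nu=\int_S\ip{p_\nu\circ a}{q_\nu\circ b}\,d\lambda
&=\ip{T_1F}{T_1F'}_{L^2(\lambda)}+O(\delta)\\
&=\E\ip{P(A_S)}{Q(B_S)}+O(\delta).
\end{align*}
The last expectation has absolute value at most $\delta\,\E\big[|A_S||B_S|\big]\leq\delta$.
\end{proof}

\begin{lemma}\label{lem:uniform}
There is a probability measure $\nu$ on $\mathcal T$ such that $p_\nu$ is $G$-equivariant and $\sup_{\mathcal T}|\Delta_\nu|=O(\delta)$.
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the set of $G$-invariant probability measures on $\mathcal T$. It is nonempty, convex and weakly compact. Put $\Theta(\nu,\mu):=\int|\Delta_\nu|\,d\mu$.

We check continuity in $\nu$. The characteristic function of $A_{\mathcal T}$ is
$$\xi\longmapsto\exp\int_{\mathcal T}\big(e^{i\ip{\xi}{a}}-1-i\ip{\xi}{a}\big)\,t^{-2}\,d\nu,$$
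and that of $B_{\mathcal T}$ is similar. The integrand is continuous on $\mathcal T$. So if $\nu_j\to\nu$, then $Y_{\nu_j}\to Y_\nu$ in law, with bounded second moments. As $P$ is continuous and has linear growth, $p_{\nu_j}\to p_\nu$ pointwise. The derivative bound makes the convergence uniform on the unit ball. Hence $\Delta_{\nu_j}\to\Delta_\nu$ uniformly.

By Ky Fan's inequality and Lemma~\ref{lem:average}, some $\nu\in\mathcal K$ satisfies $\int|\Delta_\nu|\,d\mu=O(\delta)$ for all $\mu\in\mathcal K$. The law of $Y_\nu+\Gamma$ is $G$-invariant. So $p_\nu$ is equivariant and $\Delta_\nu$ is constant on orbits. Taking for $\mu$ the invariant measure on an arbitrary orbit finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:chain}}]
Take $\nu$ from Lemma~\ref{lem:uniform}. For $t\in[t_0,1]$ define $P^tx:=t^{-1}p_\nu(tx)$ on $\Sp(H)$, and extend by positive homogeneity. The lemma says that each $P^t$ is an $O(\delta)$-projection. The family is continuous in $t$ for $\|\cdot\|$.

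By \eqref{eq:top}, $\|P^1-P\|\leq12\delta$. By \eqref{eq:bottom}, $P^{t_0}$ is within $\delta$ of the equivariant linear map $L:=dp_\nu(0)$, which is therefore an $O(\delta)$-projection as well. Items (b) and (d) of Lemma~\ref{lem:basic} show that $L-L^{\mathsf T}$ and $L^2-L$ have norm $O(\delta)$. So the spectrum of $\frac12(L+L^{\mathsf T})$ lies within $O(\delta)$ of $\{0,1\}$. Its spectral projection for the interval $(\frac12,\infty)$ is equivariant and lies within $O(\delta)$ of $L$.

The required sequence consists of $P$, then the maps $P^t$ along a fine subdivision from $t=1$ down to $t=t_0$, and finally this spectral projection.
\end{proof}

\section{Construction of the linear model.}\label{sec:model}

Let $X$ be as in the Main Theorem. Truncating its metric at $\pi$ preserves the hypothesis and affects none of the conclusions, so we assume $\operatorname{diam}X\leq\pi$. By the remark after \eqref{eq:weights}, there is a continuous $O(\eps)$-isometry from $X$ to $\Sp^n$. After multiplying $\eps$ by an absolute constant, we may assume throughout this section that
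$$\phi:X\longrightarrow\Sp^n\quad\text{is a continuous $\eps$-isometry.}$$
We choose $C$, and then $\eps_0$, at the end, so as to absorb the absolute constants below.

\subsection{From metric spaces to approximate projections.}

We first embed $X$ equivariantly by recording all translates of $\phi$. For approximate linear representations this dilation is a standard device; see for example \cite{GH}.

\begin{proposition}\label{prop:embed}
There are a representation $H$, a $G$-map $J:X\to\Sp(H)$, and an $O(\eps)$-projection $P$ on $H$ such that:
\begin{enumerate}
\item[(i)] $\dis(J)=O(\eps)$;
\item[(ii)] $Q(Jx)=O(\eps)$ for all $x\in X$;
\item[(iii)] for each $\xi\in\Sp(H)$ there are $s\in[0,1]$ and $z\in X$ with $P\xi=sJz+O(\eps)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $G$ acts by isometries, each $\phi_g(x):=\phi(g^{-1}x)$ is an $\eps$-chart of $X$. Define
$$J:X\longrightarrow L^2(G;\R^{n+1}),\qquad (Jx)(g):=\phi_g(x).$$
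This is a map into the unit sphere, and it is equivariant for left translation. Integrating over $g$ and using Lemma~\ref{lem:chart}, we obtain
\begin{gather}
\ip{Jx}{Jy}=c(x,y)+O(\eps),\label{eq:J1}\\
\Big|\sum a_iJx_i\Big|=\sup_{y\in X}\Big|\sum a_i\,c(x_i,y)\Big|+O(\eps)\sum|a_i|.\label{eq:J2}
\end{gather}
We claim also that
\begin{equation}\label{eq:J3}
\text{each unit vector $\xi$ admits $s\in[0,1]$, $z\in X$ with }\sup_{x\in X}|\ip{\xi-sJz}{Jx}|=O(\eps).
\end{equation}
Let $\mathcal C\subset C(X)$ be the set of functions that lie within $3\eps$ of $\ip{v}{\phi(\cdot)}$ for some $v$ with $|v|\leq1$. It is closed and convex, and it contains $0$. Given $g\in G$ and $e\in\Sp^n$, choose $z$ with $\phi_g(z)$ within $\eps$ of $e$. Then $\ip{e}{\phi_g(\cdot)}$ is within $2\eps$ of $c(z,\cdot)$, and so within $3\eps$ of $\ip{\phi z}{\phi(\cdot)}$. Thus it belongs to $\mathcal C$. Since $\int|\xi(g)|\,dg\leq1$, it follows that
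$$\ip{\xi}{J(\cdot)}=\int\ip{\xi(g)}{\phi_g(\cdot)}\,dg\in\mathcal C.$$
Write the corresponding $v$ as $s\,\phi z+O(\eps)$ and use \eqref{eq:J1}. This proves \eqref{eq:J3}.

By the Peter--Weyl theorem, the compact set $J(X)$ lies within $\eps$ of a finite-dimensional invariant subspace $H$. Replace $J$ by its normalized projection to $H$. This changes $J$ by $O(\eps)$, so \eqref{eq:J1}--\eqref{eq:J3} persist. Item (i) follows from \eqref{eq:J2} and Lemma~\ref{lem:chart}, by comparison with $\phi$.

Let $\mathcal B$ be the convex hull of $J(X)\cup\{0\}$. For a unit vector $\xi$ consider the conditions
\begin{equation}\label{eq:good}
w\in\mathcal B,\qquad|\ip{\xi-w}{w'}|\leq\kappa\ \text{ for all }w'\in\mathcal B.
\end{equation}
They are closed and convex in $w$, and they are $G$-invariant in the pair $(\xi,w)$. By \eqref{eq:J3}, there is $\kappa=O(\eps)$ such that on each $\eps$-ball of $\Sp(H)$ they hold with a constant $w$. A partition of unity gives a continuous solution $w(\xi)$. Then $P\xi:=\int g^{-1}w(g\xi)\,dg$ is an equivariant continuous solution. Extend it by positive homogeneity. Taking $w'=P\xi'$ in \eqref{eq:good} shows that $P$ is a $\kappa$-projection.

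The vector $Q(Jx)$ has the form $\sum a_iJx_i$ with $\sum|a_i|\leq2$. Its inner product with every $Jy$ is $O(\eps)$. So (ii) follows from \eqref{eq:J1} and \eqref{eq:J2}. For (iii), write $P\xi=\sum a_iJx_i$ with $\sum|a_i|\leq1$, and choose $s,z$ with $\sum a_i\phi x_i-s\,\phi z=O(\eps)$. Comparing \eqref{eq:norm} with \eqref{eq:J2} gives $P\xi-sJz=O(\eps)$.
\end{proof}

For the rest of the section, $P=P_0,\dots,P_m$ is the sequence given by Theorem~\ref{thm:chain}. We put
$$Q_j:=\mathrm{id}-P_j\qquad\text{and}\qquad V:=P_m(H).$$

\subsection{From approximate projections to $G$-correspondences.}

If we composed the $m$ steps, their errors would add up. We perform them side by side instead, in $m$ copies of $H$. This is a metric form of the telescoping trick familiar from $K$-theory.

\begin{proposition}\label{prop:stable}
With $U:=H^{m}$ we have $\dgh^G\big(X*\Sp(U),\Sp(V\oplus U)\big)=O(\eps)$. Moreover $\dim V=n+1$, and $\dst(X,\Sp(W))\geq\frac12-O(\eps)$ for every nonzero $W\not\cong V$.
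\end{proposition}
\begin{proof}
For a point $y=(sx,u_1,\dots,u_m)$ of $X*\Sp(U)$, put $u_0:=sJx$ and
$$F(y):=\big(P_0u_0+Q_1u_1,\ P_1u_1+Q_2u_2,\ \dots,\ P_{m-1}u_{m-1}+Q_mu_m,\ P_mu_m\big)\in U\oplus V.$$
This map is equivariant. We show that $F/|F|$ is an $O(\eps)$-chart.

\emph{Inner products.} For all $u,u'\in H$ we have
\begin{gather*}
\ip{P_ju}{P_ju'}+\ip{Q_ju}{Q_ju'}=\ip{u}{u'}+O(\eps)|u||u'|,\\
\ip{P_{j-1}u}{Q_ju'}=O(\eps)|u||u'|.
\end{gather*}
Also $Q_0u_0=O(\eps)$, by Proposition~\ref{prop:embed}(ii). Hence
$$\ip{F(y)}{F(y')}=\sum_{j=0}^m\ip{u_j}{u_j'}+O(\eps)\Big(1+\sum_{|i-j|\leq1}|u_i||u_j'|\Big).$$
The last sum is at most $3$ by the Cauchy--Schwarz inequality, whatever the value of $m$. By \eqref{eq:J1}, $\ip{F(y)}{F(y')}=c(y,y')+O(\eps)$. In particular $|F(y)|=1+O(\eps)$.

\emph{Density.} Let $w=(w_1,\dots,w_{m+1})$ be a unit vector of $U\oplus V$. By Proposition~\ref{prop:embed}(iii), choose $s\geq0$ and $x\in X$ such that $u_0:=sJx$ equals $P_0w_1+O(\eps)$. Then $P_0u_0=P_0w_1+O(\eps)$. For $1\leq j\leq m$ put $u_j:=Q_jw_j+P_jw_{j+1}$. Items (c) and (d) of Lemma~\ref{lem:basic}, applied to $P_j$ and to $Q_j$, give
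$$P_ju_j=P_jw_{j+1}+O(\eps)(|w_j|+|w_{j+1}|),\qquad Q_ju_j=Q_jw_j+O(\eps)(|w_j|+|w_{j+1}|).$$
Moreover $P_{j-1}w_j+Q_jw_j=w_j+O(\eps)|w_j|$ and $P_mw_{m+1}=w_{m+1}$. Summing the squares of the errors, we find that the formula for $F$ sends $(sx,u_1,\dots,u_m)$ to $w+O(\eps)$. The formula is positively homogeneous, so we may rescale this tuple to a point of $X*\Sp(U)$. Thus $F/|F|$ has $O(\eps)$-dense image.

By Lemma~\ref{lem:join}, $(sx,u)\mapsto(s\,\phi x,u)$ is an $\eps$-isometry from $X*\Sp(U)$ to $\Sp(\R^{n+1}\oplus U)$. In particular it is an $\eps$-chart. Comparing the two charts by Lemma~\ref{lem:chart} gives $\dis(F/|F|)=O(\eps)$. The pairs $(y,w)$ with $w$ within a suitable distance $O(\eps)$ of $F(y)/|F(y)|$ therefore form a $G$-correspondence of distortion $O(\eps)$.

It follows that $\dgh\big(\Sp(\R^{n+1}\oplus U),\Sp(V\oplus U)\big)=O(\eps)$. Theorem~\ref{thm:gap} for the trivial group gives $\dim V=n+1$. The last assertion follows from Theorem~\ref{thm:gap} for $G$ and the triangle inequality for $\dst$.
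\end{proof}

\begin{remark}
The linear dependence on $\eps$ cannot be improved. Let $X$ be $\Sp^n$ with its metric multiplied by $1-t$, where $0<t\leq\frac12$. Then $\dgh(X,\Sp^n)\leq\frac{\pi t}2$. In any join $X*\Sp(U)$, a point of $X$ is within $(1-t)\pi$ of every other point. So the join is at distance at least $\frac{\pi t}2$ from every unit sphere.
\end{remark}

\begin{question}\label{q:unstable}
Does $\dgh^G(X,\Sp(V))$ itself tend to $0$ with $\eps$, uniformly in $n$ and $G$?
\end{question}

\begin{proposition}\label{prop:kernel}
If $k\in G$ acts trivially on $V$, then $d(kx,x)=O(\eps)$ for all $x\in X$.
\end{proposition}
\begin{proof}
Let $N\leq G$ be the kernel of $V$, and let $H^N$ be the subspace of $N$-fixed vectors. Call an index $j$ \emph{occupied} if some nonzero $\xi\perp H^N$ satisfies $|Q_j\xi|\leq\frac12|\xi|$. Since $V\subseteq H^N$, the index $m$ is not occupied.

Suppose that $j<m$ is occupied by a unit vector $\xi$. The component of $P_j\xi$ in $H^N$ is $\int_NP_j(k\xi)\,dk$. This is $O(\eps)$ by Lemma~\ref{lem:basic}(b), because $\int_Nk\xi\,dk=0$. Let $\xi'$ be the component orthogonal to $H^N$. Then $|\xi'|\geq\frac12-O(\eps)$, and $Q_{j+1}\xi'=O(\eps)$ by Lemma~\ref{lem:basic}. So $j+1$ is occupied. We conclude that $0$ is not occupied.

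For $k\in N$, the vector $\xi:=J(kx)-Jx$ is orthogonal to $H^N$. It satisfies $Q_0\xi=O(\eps)$ by Proposition~\ref{prop:embed}(ii) and Lemma~\ref{lem:basic}(c). Hence $|\xi|\leq2|Q_0\xi|=O(\eps)$, and Proposition~\ref{prop:embed}(i) finishes the proof.
\end{proof}

\subsection{The $G$-homotopy type.}

\begin{proposition}\label{prop:vr}
Item 3 of the Main Theorem holds for $V$.
\end{proposition}

\begin{proposition}\label{prop:degree}
For every compact $G$ there are a $G$-map $h:X\to\Sp(V)$ and a map $\theta:\Sp(V)\to\Sp^n$ such that $\theta\circ h$ is homotopic to $\phi$.
\end{proposition}

\begin{corollary}\label{cor:HG}
Let $X$ be as in the Main Theorem, with $G$ finite. Suppose that the map $x\mapsto\delta_x$ is a $G$-homotopy equivalence $X\to\vrm(X;r)$ for all $0<r\leq2C\eps$. Then $X$ is $G$-homotopy equivalent to $\Sp(V)$.
\end{corollary}
\begin{proof}
Take $r=C\eps$ in item 3. The inclusion $\vrm(X;r)\to\vrm(X;2r)$ is then a $G$-homotopy equivalence, so $\Psi\circ\Phi\simeq_G\mathrm{id}$.
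\end{proof}

By the equivariant Hausmann theorem of \cite{LM}, the extra hypothesis holds for a closed Riemannian manifold with $\sec\leq\kappa$, where $\kappa>0$, provided that its convexity radius and $\frac{\pi}{4\sqrt\kappa}$ are both at least $2C\eps$.

Both propositions come from the next lemma. On the cone $\{\xi\neq0:|Q_j\xi|\leq\frac12|\xi|\}$ define $\pi_j(\xi):=P_j\xi/|P_j\xi|$, and let $Z_j\subseteq\Sp(H)$ be the image of $\pi_j$. Then $Z_m=\Sp(V)$. By Lemma~\ref{lem:basic}(d), $Q_j=O(\eps)$ on $Z_j$. So for $|i-j|\leq1$ the map $\pi_i$ sends $Z_j$ to $Z_i$, and it moves each point by $O(\eps)$. Put
$$u:=\pi_m\circ\cdots\circ\pi_1:Z_0\to\Sp(V),\qquad v:=\pi_0\circ\cdots\circ\pi_{m-1}:\Sp(V)\to Z_0 .$$

\begin{lemma}\label{lem:cancel}
\begin{enumerate}
\item Let $|i-j|\leq1$, and let $\alpha:Z_j\to H$ be a $G$-map with $|\alpha(\xi)-\xi|\leq\frac1{10}$ for all $\xi$. Then $\pi_i\circ\alpha\simeq_G\pi_i$ as maps $Z_j\to Z_i$.
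\item $u\circ v\simeq_G\mathrm{id}_{\Sp(V)}$, and $v\circ u\simeq_G\pi_0$ as maps $Z_0\to Z_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A point $\zeta$ on the segment from $\xi$ to $\alpha(\xi)$ satisfies $|Q_i\zeta|\leq\frac15+O(\eps)\leq\frac12|\zeta|$, by items (a) and (c) of Lemma~\ref{lem:basic}. Applying $\pi_i$ to these segments proves item 1.

For $m\geq2$, apply item 1 to $\alpha=\pi_{m-1}\circ\pi_m$ on $Z_{m-1}$, with $i=m-2$. This cancels two factors in the middle of $v\circ u$ and leaves the same composition with $m-1$ in place of $m$. Repeating, we reach $\pi_0\circ\pi_1\simeq_G\pi_0$. By symmetry $u\circ v\simeq_G\pi_m$, which is the identity on $\Sp(V)$.
\end{proof}

By Proposition~\ref{prop:embed}(iii), every point of $Z_0$ is within $O(\eps)$ of $J(X)$. Apply \eqref{eq:weights} to a finite $\eps$-net of $X$, with $w=J$ and distances measured in $H$. We obtain a map $\sigma$ from $Z_0$ to the probability measures on the net, such that
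\begin{equation}\label{eq:sigma}
Jx=\xi+O(\eps)\quad\text{for all }x\in\operatorname{supp}\sigma(\xi).
\end{equation}
In particular, $\operatorname{supp}\sigma(\xi)$ has diameter $O(\eps)$. If $G$ is finite we take the net invariant, and then $\sigma$ is equivariant.

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:vr}}]
For $\mu\in\vrm(X;r)$ put $b(\mu):=\int J\,d\mu$. Since $r\leq\frac\pi3$, \eqref{eq:J1} gives $|b(\mu)|^2\geq\frac12-O(\eps)$. Also $Q_0b(\mu)=O(\eps)$, by Proposition~\ref{prop:embed}(ii) and Lemma~\ref{lem:basic}(c). So $\beta:=\pi_0\circ b$ is a $G$-map into $Z_0$, and $\beta=b/|b|+O(\eps)$. Define
$$\Phi:=u\circ\beta,\qquad\Psi:=\sigma\circ v.$$
By \eqref{eq:sigma}, $b\circ\sigma$ moves points by $O(\eps)$. Lemma~\ref{lem:cancel} therefore gives
$$\Phi\circ\Psi\simeq_G u\circ\pi_0\circ v\simeq_G u\circ v\simeq_G\mathrm{id}\qquad\text{and}\qquad\Psi\circ\Phi\simeq_G\sigma\circ\pi_0\circ\beta.$$

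Let $x\in\operatorname{supp}\mu$. The set $J(\operatorname{supp}\mu)$ lies in a spherical cap about $Jx$ of radius $r+O(\eps)<\frac\pi2$. This cap is convex, so it contains $b(\mu)/|b(\mu)|$. By \eqref{eq:sigma} and Proposition~\ref{prop:embed}(i), the support of $\sigma(\pi_0(\beta(\mu)))$ lies within $r+O(\eps)$ of $x$. Hence the straight-line homotopy from $\sigma\circ\pi_0\circ\beta$ to the inclusion stays in $\vrm(X;r+C\eps)$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:degree}}]
Let $\psi:Z_0\to\Sp^n$ send $\xi$ to the normalization of $\int\phi\,d\sigma(\xi)$. Put $h:=u\circ\pi_0\circ J$ and $\theta:=\psi\circ v$. By Lemma~\ref{lem:cancel}, $\theta\circ h$ is homotopic to $\psi\circ\pi_0\circ\pi_0\circ J$. By \eqref{eq:sigma}, this map is within $O(\eps)$ of $\phi$, and so it is homotopic to $\phi$.
\end{proof}

This completes the proof of the Main Theorem.

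\begin{remark}[Earlier linearization theorems]\label{rem:history}
\begin{enumerate}
\item Grove, Karcher and Ruh \cite{GKR} linearize isometric actions on simply connected manifolds whose curvature is pinched near $1$, with a pinching constant independent of the dimension. Their method uses a connection of small curvature, which a general metric space does not have.
\item If the threshold may depend on $n$, there is a direct route. One transports the action to $\Sp^n$, approximates each resulting almost isometry by an orthogonal map, and applies Kazhdan's theorem on approximate representations \cite{Kaz}. Benjamini \cite{Ben} uses almost actions and Kazhdan's theorem to study finite homogeneous spaces near spheres.
\item That route cannot give an absolute threshold. Approximation by an isometry costs a factor of order $\log n$, and the loss is real; see Matou\v{s}kov\'a \cite{Mat} and Kalton \cite{Kal}. The basic example is the map $(z_j)_j\mapsto(z_je^{i\eps\log|z_j|})_j$ on the unit sphere of $\C^N$. Its distortion is $O(\eps)$, but it is far from every isometry once $\eps\log N$ is large.
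\end{enumerate}
\end{remark}

\section{Applications to actions on manifolds.}

\subsection{Groups of almost isometries.}

\begin{theorem}\label{thm:homeo}
There is an absolute constant $\eps_1>0$ with the following property. Let a compact Lie group $G$, possibly finite, act continuously and effectively on $\Sp^n$, $n\geq1$. Suppose that
$$|d(gx,gy)-d(x,y)|\leq\eps_1\quad\text{for all }g\in G\text{ and }x,y\in\Sp^n.$$
Then there are a faithful representation $V$ of dimension $n+1$ and a $G$-map $\Sp^n\to\Sp(V)$ of degree $\pm1$. If the given action is free, so is the action on $\Sp(V)$.
\end{theorem}

\begin{remark}
For each $n>5$, some finite group acts effectively on $\Sp^n$ but does not embed in $\mathrm{O}(n+1)$ \cite{Zim}. There are also finite groups that act freely on a sphere but have no free linear action on any sphere \cite{Pet}. By Theorem~\ref{thm:homeo}, every such action, and every conjugate of it, distorts some distance by more than $\eps_1$.
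\end{remark}

We deduce this theorem and the next from one lemma.

\begin{lemma}\label{lem:smith}
In the setting of Section~\ref{sec:model}, suppose that $G$ is a compact Lie group, that $X$ is homeomorphic to $\Sp^n$, and that $\phi$ has degree $\pm1$. Then $h:X\to\Sp(V)$ has degree $\pm1$. If the action on $X$ is effective, or free, then so is the action on $\Sp(V)$.
\end{lemma}
\begin{proof}
The statement on degrees follows from Proposition~\ref{prop:degree}. Let $N\leq G$ have prime order $p$. By Smith theory, if a compact $N$-pair has zero \v{C}ech cohomology with $\mathbb F_p$ coefficients, then so does its pair of fixed sets \cite[Section III.7]{Bre}. Apply this to the mapping cylinder of $h$ relative to $X$. We find that $X^N$ and $\Sp(V)^N$ have the same cohomology.

If $N$ acts trivially on $V$, then $\check H^n(X^N;\mathbb F_p)\neq0$, which forces the closed set $X^N$ to be all of $X$. If $X^N$ is empty, then so is $\Sp(V)^N$. The lemma follows, since every nontrivial compact Lie group contains a subgroup of prime order.
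\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:homeo}}]
Let $X$ be $\Sp^n$ with the invariant metric $\max_{g}d(gx,gy)$. This metric induces the usual topology, and the identity $X\to\Sp^n$ is an $\eps_1$-isometry. Apply Lemma~\ref{lem:smith}.
\end{proof}

\subsection{Positive curvature and large radius.}

Recall that $\operatorname{rad}M:=\min_x\max_yd(x,y)$. If $\sec\geq1$, then $\operatorname{rad}M\leq\pi$.

\begin{theorem}\label{thm:radius}
There is an absolute constant $\eps_2>0$ with the following property. Let $M$ be a closed connected Riemannian $n$-manifold, $n\geq2$, with $\sec\geq1$ and $\operatorname{rad}M\geq\pi-\eps_2$. Then $\operatorname{Isom}(M)$ is isomorphic to a subgroup of $\mathrm{O}(n+1)$. Every Riemannian manifold covered by $M$ is homotopy equivalent to a spherical space form.
\end{theorem}

No upper curvature bound is assumed. The farthest point construction in the proof comes from Grove and Petersen \cite{GP}.

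\begin{proof}
Write $\eta:=\eps_2$. By the diameter sphere theorem \cite{GS}, $M$ is homeomorphic to $\Sp^n$. We construct a continuous $O(\eta)$-isometry $\phi:M\to\Sp^n$ of degree $\pm1$.

Fix $p\in M$ and identify $T_pM$ with a tangent space of $\Sp^n$. For each $x\in M$ choose a minimal geodesic from $p$ to $x$. Let $\ell x$ be the endpoint of the geodesic of $\Sp^n$ with the same direction and length. By Toponogov's theorem, $d(\ell x,\ell y)\geq d(x,y)$. Given $x$ and $y$, choose $y'$ with $d(y,y')\geq\pi-\eta$. Spherical triangles have perimeter at most $2\pi$, so
$$d(\ell x,\ell y)\leq2\pi-d(x,y')-d(y,y')\leq d(x,y)+2\eta.$$
Thus $\dis(\ell)\leq2\eta$. Let $\phi$ be a map within $O(\eta)$ of $\ell$.

For $\mu\in\vrm(M;\frac12)$, the function $f_\mu:=\int\cos d(x,\cdot)\,d\mu(x)$ has a negative minimum, by the radius bound. Suppose that two minimum points are joined by a minimal geodesic of length $l>0$, with midpoint $z$. Toponogov's theorem gives $\cos(l/2)f_\mu(z)\leq\min f_\mu$, which is impossible. So the minimum point $a(\mu)$ is unique, and by compactness it depends continuously on $\mu$. The map $x\mapsto a(\delta_x)$ has no fixed point. By the Lefschetz theorem its degree is $\pm1$.

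Let $\Omega\subseteq\Sp^n$ be the open $\eta$-neighborhood of $\phi(M)$. Construction \eqref{eq:weights} gives a map $\sigma:\Omega\to\vrm(M;\frac12)$ such that $\sigma(\phi x)$ is supported within $O(\eta)$ of $x$. The homotopy $a\big((1-t)\delta_x+t\,\sigma(\phi x)\big)$ shows that $a\circ\sigma\circ\phi$ has degree $\pm1$. Hence $H_n(\Omega;\Z)\neq0$, so $\Omega=\Sp^n$. Thus $\phi$ is an $O(\eta)$-isometry of degree $\pm1$.

Lemma~\ref{lem:smith} with $G=\operatorname{Isom}(M)$ gives the first assertion. For the second, let $G$ be a deck group, which is finite and acts freely. The lemma shows that $\Sp(V)/G$ is a spherical space form. The map $M/G\to\Sp(V)/G$ induced by $h$ is an isomorphism on fundamental groups, and it lifts to a homotopy equivalence of universal covers. By Whitehead's theorem it is a homotopy equivalence.
\end{proof}

\subsection{Equivariant tangent bundles.}

The rigidity theorem of \cite{LM} yields a $G$-homotopy equivalence between $G$-manifolds that are close for $\dgh^G$. We finish by showing that, under two-sided curvature bounds, the linear data are preserved as well.

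\begin{theorem}\label{thm:tangent}
There is an absolute constant $\eps_3>0$ with the following property. Let a finite group $G$ act isometrically on closed connected Riemannian manifolds $M$ and $M'$ with $|\sec|\leq1$ and injectivity radius at least $1$. If $\dgh^G(M,M')<\eps_3$, then there are a $G$-homotopy equivalence $f:M\to M'$ and a representation $U$ with
$$TM\oplus U\cong f^*TM'\oplus U$$
as $G$-vector bundles. In particular, $T_xM\cong T_{f(x)}M'$ as representations of the stabilizer of $x$.
\end{theorem}

\begin{proof}
Write $\eps:=\eps_3$ and take a $G$-correspondence $R$ of distortion less than $2\eps$. Apply \eqref{eq:weights} to a finite invariant subset of $R$ with $\eps$-dense projections, and take Riemannian centers of mass \cite{Kar}. This gives $G$-maps $f:M\to M'$ and $f':M'\to M$ of distortion $O(\eps)$, whose compositions move points by $O(\eps)$. Homotopies along minimal geodesics show that $f$ is a $G$-homotopy equivalence. In particular $E:=TM$ and $E':=f^*TM'$ have the same rank $n$.

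Put $s:=\eps^{1/3}$. For $w\in E_x$ with $|w|\leq1$ let
$$\omega(w):=s^{-1}\exp_{f(x)}^{-1}\big(f(\exp_x sw)\big)\in E'_x .$$
By Rauch's theorem, $|\omega w-\omega w'|=|w-w'|+O(s^2)$. Since $\omega(0)=0$, polarization gives $\ip{\omega w}{\omega w'}=\ip{w}{w'}+O(s^2)$. For a unit vector $z\in E_x\otimes\C$ put
$$F(z):=\frac1\pi\int_0^{2\pi}e^{i\theta}\,\omega\big(\operatorname{Re}(e^{-i\theta}z)\big)\,d\theta\in E'_x\otimes\C.$$
If $\omega$ is replaced by the identity, the integral returns $z$. Expanding $|F(z)|^2$ as a double integral therefore gives $|F(z)|^2=1+O(s^2)$. So $F$ never vanishes. It commutes with $G$, with multiplication by unit scalars, and with complex conjugation.

We conclude by comparing Euler classes, an argument going back to the homotopy rigidity of linear actions \cite{Liu}. Let the circle $\mathbb T$ act trivially on $M$ and by scalars on the complexified bundles, and equip $\mathbb T$ with the involution given by conjugation. Decomposition into weight spaces gives
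$$KR_{G\times\mathbb T}(M)=KO_G(M)[t,t^{-1}].$$
By the Thom isomorphism for Real equivariant bundles \cite{Ati}, the kernel of the pullback to the unit sphere bundle of $E\otimes\C$ is generated by
$$e(E):=\sum_{k=0}^n(-1)^k[\Lambda^kE]\,t^k.$$
On that sphere bundle, $F$ is a nowhere vanishing invariant section of the pullback of $E'\otimes\C$. Hence $e(E')=q\,e(E)$ for some Laurent polynomial $q$. Both Euler classes have constant term $1$ and an invertible leading coefficient in degree $n$. So $q=1$. Comparing coefficients of $t$ gives $[E]=[E']$ in $KO_G(M)$, which is the assertion.
\end{proof}

\end{document}
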